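\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[Theorem]{Remark}

\begin{document}
\title[Eigenfunctions on arbitrary polygons]{A power saving for the sup norm
of eigenfunctions on arbitrary polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the normalized Laplace eigenfunctions of any polygon, rational or
not, are $O(\lambda^{1/2-1/1200})$ in the sup norm. This follows from the sharp
$L^2-L^\infty$ estimate for spectral windows of polynomially small width on flat
surfaces with conical points and Aharonov--Bohm fluxes.
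\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $\Omega\subset\R^2$ be a polygon, by which we mean a bounded Lipschitz domain
whose boundary is a finite union of segments. We study the eigenvalue problem
\begin{equation}\label{eq:polygon}
-\Delta\phi_j=\lambda_j^2\phi_j\quad\text{in }\Omega,
\end{equation}
where each side carries either the Dirichlet or the Neumann condition, and the
$\phi_j$ form an orthonormal basis of $L^2(\Omega)$. Nothing is assumed about the
angles of $\Omega$. The question is how large $\|\phi_j\|_{L^\infty}$ can be.

It is convenient to view \eqref{eq:polygon} as a special case of a problem without
boundary. Let $X$ be a closed connected oriented surface with a flat metric having
finitely many conical points, and let $V\neq\emptyset$ be a finite set containing
them. Let $E$ be a Hermitian line bundle over $X\setminus V$ with a flat unitary
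connection $\nabla$; its holonomies around the points of $V$ are Aharonov--Bohm
fluxes. We denote by $\mathcal L$ the Friedrichs extension of $\nabla^*\nabla$ from
$C_c^\infty(X\setminus V;E)$. By Neumann bracketing on a triangulation,
$\mathcal L$ has an orthonormal basis of eigenfunctions,
$\mathcal L\phi_j=\lambda_j^2\phi_j$ with $\lambda_j\geq0$, and
\begin{equation}\label{eq:count}
\#\{j:\lambda_j\leq\lambda\}\leq C\lambda^2,\qquad\lambda\geq1.
\end{equation}
Given a polygon, we take for $X$ its double and for $V$ the set of vertices. We
obtain $E$ by gluing the trivial bundles on the two faces, with the sign $+$ along
Neumann sides and $-$ along Dirichlet sides. Since points have zero capacity, a
solution of \eqref{eq:polygon} copied on both faces is an eigenfunction of
$\mathcal L$. The same construction allows finitely many Aharonov--Bohm solenoids
inside $\Omega$.

Around any $p\in X$ the metric is $dr^2+r^2d\theta^2$, with
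$\theta\in\R/\alpha\Z$. In a parallel unit frame, sections of $E$ are functions
satisfying $u(r,\theta+\alpha)=e^{2\pi i\beta}u(r,\theta)$ for some
$\beta\in[0,1)$. If $p\notin V$, then $(\alpha,\beta)=(2\pi,0)$. A solution of
$\mathcal Lu=\mu^2u$, $\mu>0$, has finite energy, so separation of variables gives
\begin{equation}\label{eq:expansion}
u(r,\theta)=\sum_{\nu\in\Lambda}c_\nu J_{|\nu|}(\mu r)e^{i\nu\theta},
\qquad \Lambda=\frac{2\pi}{\alpha}(\Z+\beta),
\end{equation}
where $J_\nu$ is the Bessel function of the first kind. We associate with this
expansion the kernel
\begin{equation}\label{eq:kernel}
K(z,\theta)=\sum_{\nu\in\Lambda}e^{i\pi|\nu|/2}J_{|\nu|}(z)e^{i\nu\theta},
\qquad z\geq0.
\end{equation}
Series of this form describe scaling invariant Schr\"odinger flows. Fanelli, Felli,
Fontelos and Primo \cite{FFFP1,FFFP2} obtained the $L^1-L^\infty$ time decay of such
flows on the plane by summing the series under a contour integral and proving that
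\begin{equation}\label{eq:bounded}
\sup_{z,\theta}|K(z,\theta)|<\infty.
\end{equation}
For cones without flux, \eqref{eq:bounded} is due to Ford \cite{F}. We shall apply
this idea to a stationary problem.

On a smooth closed surface one has the classical estimate
\begin{equation}\label{eq:hormander}
\|\phi_j\|_{L^\infty}\leq C(1+\lambda_j)^{1/2},
\end{equation}
see \cite{H}, and it is attained on the sphere. For polygons with Dirichlet or
Neumann conditions, Blair, Ford and Marzuola \cite[Theorem 1]{BFM} proved
\eqref{eq:hormander} together with the other $L^q$ bounds of Sogge \cite{So}, in
particular
\begin{equation}\label{eq:L6}
\|\phi_j\|_{L^6}\leq C(1+\lambda_j)^{1/6}.
\end{equation}
Much work has gone into improving \eqref{eq:hormander}, and its version for narrow
spectral windows (see the survey \cite{G}). The results are of two kinds:
\begin{itemize}
\item under assumptions on the geodesic loops or on the curvature of a smooth
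manifold, one gains a factor $o(1)$ \cite{SZ} or a power of $\log\lambda_j$
\cite{B,CG};
\item one gains a power of $\lambda_j$ in the presence of special structure, as for
arithmetic surfaces \cite{IS}, some surfaces of revolution \cite{C}, or magnetic
Laplacians on hyperbolic surfaces at the critical energy \cite{CL}.
\end{itemize}
Rectangles, and the three triangles which tile the plane by reflections, belong to
the second group, because their eigenfunctions are trigonometric polynomials. For a
general polygon we know of no published improvement of the exponent $1/2$. There are
two obstacles. Waves are diffracted by the vertices, and the point where $|\phi_j|$
is largest may approach a vertex at any rate. Moreover, when the angles are not
rational multiples of $\pi$, the billiard flow has no known first integral that
would control the orbits issuing from a given point.

Here we show that a power saving holds for every polygon, with an exponent that does
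not depend on the polygon.

\begin{Theorem}\label{thm:main}
Let $X$, $V$, $E$ be as above. There exists $C=C(X,E)$ such that, for all
$\lambda\geq1$ and $\lambda^{-1/600}\leq\eta\leq1$,
\begin{equation}\label{eq:main}
\sup_{x\in X\setminus V}\ \sum_{\lambda\leq\lambda_j\leq\lambda+\eta}|\phi_j(x)|^2
\leq C\lambda\eta.
\end{equation}
\end{Theorem}

The left-hand side is the square of the $L^2\to L^\infty$ norm of the spectral
projector. The order $\lambda\eta$ cannot be lowered: the counting function in
\eqref{eq:count} is comparable to $\lambda^2$ for large $\lambda$, so some windows
contain at least $c\lambda\eta$ frequencies. Keeping one term in \eqref{eq:main},
and interpolating with \eqref{eq:L6}, we obtain the following.

\begin{Corollary}\label{cor:main}
For every polygon $\Omega$, the eigenfunctions in \eqref{eq:polygon} satisfy
\[
\|\phi_j\|_{L^\infty(\Omega)}\leq C(1+\lambda_j)^{\frac12-\frac1{1200}}.
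\]
If the same boundary condition is imposed on all sides, then for $6<q<\infty$
\[
\|\phi_j\|_{L^q(\Omega)}\leq
C(1+\lambda_j)^{\frac12-\frac2q-\frac1{1200}\left(1-\frac6q\right)}.
\]
The constants depend only on $\Omega$ and on the boundary conditions.
\end{Corollary}

We have not optimized the number $1/600$, and we make no claim for $q\leq6$.

The proof runs as follows. Near a point $p$, conical or not, an eigenfunction is the
integral of $K$ against an amplitude $W(\theta)$ attached to the rays leaving $p$. By
\eqref{eq:bounded} it is controlled by the $L^1$ norm of $W$, however close to $p$ it
is evaluated. Hence a set of directions of small measure contributes little. In the
remaining directions, $W$ can be measured anywhere along a long flat strip, and
averaging along the strip gains its length. This is done in Section
\ref{sec:proof}; the separation of looping from non-looping directions follows
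\cite{SZ,CG}. The main new point is that, from \emph{every} base point, most rays are
surrounded by a flat strip of polynomial length. This is proved in Section
\ref{sec:rays}. The facts about Bessel functions that we use are collected in the
appendices.

\section{Recurrence properties of radial geodesics}\label{sec:rays}

We need to know how long a ray leaving a given point typically travels before it
comes close to a conical point, or back to its origin. For Liouville measure this is
easy: the orbits that come within $w$ of a finite set before time $T\geq1$ have
measure $O(wT)$. However, the rays from one point form a null set, and an estimate
valid for almost every base point says nothing about a supremum.

Let $P\supset V$ be a finite set of \emph{marked points}. In this section geodesics
are unit speed straight lines in $X\setminus P$, continued in both directions until
they reach $P$. We call $\rho\in(0,1]$ \emph{admissible} if the balls $B(p,2\rho)$,
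$p\in P$, are disjoint and each is isometric to the ball of radius $2\rho$ about the
tip of a flat cone, of angle $\alpha_p$. Set
\[
\Theta_p=\R/\alpha_p\Z,\qquad \Theta=\bigsqcup_{p\in P}\Theta_p,\qquad
c_0=\min\Big\{\frac1{100},\ \min_{v\in V}\alpha_v\Big\}.
\]
For $\theta\in\Theta_p$, let $\gamma_\theta$ be the geodesic leaving $p$ at time $0$
in the direction $\theta$.

Let $0<w\leq c_0\rho$. A time $t$ is a \emph{$w$-passage} of a geodesic $\gamma$ if
a segment of length at most $w$, perpendicular to $\gamma$ at $\gamma(t)$, ends in
$P$. Length zero is allowed, so endpoints of $\gamma$ are passages. We denote by
$\tau_w(\theta)\in(0,\infty]$ the first positive $w$-passage of $\gamma_\theta$. The
principal statement of this section is the following.

\begin{Lemma}\label{lem:rays}
If $\rho$ is admissible and $0<w\leq c_0\rho$, then
\[
\int_\Theta\frac{d\theta}{\tau_w(\theta)^4}
\leq 4\,|\Theta|\,\rho^{-4}\Big(\frac{w}{c_0\rho}\Big)^{1/4}.
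\]
\end{Lemma}

The mechanism is a comparison of two scales $\varepsilon\ll w$. An orbit going from
one $\varepsilon$-passage to the next usually has a $w$-passage in between. Its
length is then at least the sum of a first and a last leg. By reversibility, each leg
is controlled by the distribution of $\tau_w$, with a slightly larger $w$. No
independence between the legs is needed, since convexity already gives a gain.

\begin{remark}
A geodesic joining two marked points is called a \emph{saddle connection}. For
polygons, the number of saddle connections of length at most $T$ grows
subexponentially by Katok \cite{K}, and quadratically in the rational case by Masur
\cite{M}. Scheglov \cite{Sc} obtained a weakly exponential bound for typical
triangles; his argument also exploits orbits with several close passages by a vertex.
Polynomial bounds for the complexity at almost every base point are due to Gutkin and
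Rams \cite{GR}. We use none of these results, and we do not estimate the total number
of saddle connections.
\end{remark}

\subsection{Proof of Lemma \ref{lem:rays}}

Along a line in a cone, the distance to the tip has the form
$\sqrt{s^2+(t-t_0)^2}$. This gives two facts, valid for $w\leq c_0\rho$:
\begin{itemize}
\item[(a)] two distinct $w$-passages of a geodesic are at least $\rho$ apart;
\item[(b)] if $d(\gamma(t),P)\leq w$, then $\gamma$ has a $w$-passage in
$[t-w,t+w]$.
\end{itemize}
For $\theta\in\Theta_p$, $0<r<2\rho$ and $|\vartheta|\leq\pi/2$, let
$\Phi_\theta(r\cos\vartheta,r\sin\vartheta)$ be the point with polar coordinates
$(r,\theta+\vartheta)$ around $p$. For $|s|\leq w$, let $\gamma_{\theta,s}$ be the
geodesic which equals $\Phi_\theta(t,s)$ for small $t>0$, and let
$\tau_w(\theta,s)\geq\rho$ be its first positive $w$-passage. Following the
perpendiculars to $\gamma_{\theta,s}$, we see that
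\begin{itemize}
\item[(c)] $\tau_w(\theta,s)>t$ if and only if $\Phi_\theta$ continues to a local
isometry from the strip $(0,t]\times[s-w,s+w]$ into $X\setminus P$.
\end{itemize}
We keep the name $\Phi_\theta$ for the continuation. Inclusions between strips now
give
\begin{equation}\label{eq:compare}
\tau_{w+|s|}(\theta)\leq\tau_w(\theta,s)\leq\tau_{w-|s|}(\theta),
\qquad |s|<w,\quad w+|s|\leq c_0\rho.
\end{equation}
Let
\[
F(w)=\int_\Theta\tau_w(\theta)^{-4}\,d\theta.
\]
This function is nondecreasing, and $F(w)\leq|\Theta|\rho^{-4}$ by (a). An oriented
saddle connection $\sigma$ is determined by its initial direction
$\theta_\sigma\in\Theta$, and its length satisfies $|\sigma|\geq\rho$.

\begin{Lemma}\label{lem:sum}
Let $w\leq c_0\rho$, and let $\Sigma_w$ be the set of oriented saddle connections
with no $\frac{2w}3$-passage other than their endpoints. Then
\[
\sum_{\sigma\in\Sigma_w}|\sigma|^{-5}\leq\frac3{2w}F(w).
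\]
\end{Lemma}

\begin{proof}
For any saddle connection $\sigma$ and any $v\leq w$,
\begin{equation}\label{eq:tilt}
|\theta-\theta_\sigma|\leq\frac v{|\sigma|}\quad\Longrightarrow\quad
\tau_v(\theta)\leq|\sigma|\cos(\theta-\theta_\sigma).
\end{equation}
Indeed, otherwise the strip given by (c) would contain the development of $\sigma$,
including its final point, which is marked.

Consider the arcs
$\mathcal J_\sigma=\{\theta:|\theta-\theta_\sigma|\leq w/(3|\sigma|)\}$,
$\sigma\in\Sigma_w$. By the choice of $c_0$ they do not wrap around, so they have
length $2w/(3|\sigma|)$. They are pairwise disjoint. In fact, if
$\mathcal J_\sigma$ met $\mathcal J_{\sigma'}$ with $\sigma\neq\sigma'$ and
$|\sigma|\leq|\sigma'|$, we would have
$0<|\theta_{\sigma'}-\theta_\sigma|\leq2w/(3|\sigma|)$. Then \eqref{eq:tilt} would
give $\tau_{2w/3}(\theta_{\sigma'})<|\sigma'|$, contradicting $\sigma'\in\Sigma_w$.
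Finally, $\tau_w\leq|\sigma|$ on $\mathcal J_\sigma$ by \eqref{eq:tilt}. Integrating
$\tau_w^{-4}$ over the union of the arcs proves the lemma.
\end{proof}

\begin{Lemma}\label{lem:step}
If $128\varepsilon\leq c_0\rho$, then
$F(\varepsilon/2)\leq\frac14F(128\varepsilon)$.
\end{Lemma}

\begin{proof}
Put $w=127\varepsilon$ and $N=\Theta\times[-\varepsilon,\varepsilon]$. Up to a null
set, $z=(\theta,s)\mapsto\dot\gamma_z(0)$ identifies $N$ with the set of unit vectors
at which an $\varepsilon$-passage occurs. This is a transversal to the geodesic flow,
near which Liouville measure is $dt\,d\theta\,ds$. By Poincar\'e recurrence, the
first return map to $N$ is defined almost everywhere and preserves $dz=d\theta\,ds$.
Reversal of the velocity acts on $N$ by
$(\theta,s)\mapsto(\theta+\pi\operatorname{sgn}s,-s)$, and preserves $dz$ as well.
Let $z\mapsto z^*$ be the first return map followed by reversal. It preserves $dz$,
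and $\gamma_{z^*}$ retraces $\gamma_z$ backwards from the time
$\tau_\varepsilon(z)$.

Applying \eqref{eq:compare} for $|s|\leq\varepsilon/2$, we have
\begin{equation}\label{eq:lower}
\varepsilon F(\varepsilon/2)\leq\int_N\tau_\varepsilon(z)^{-4}\,dz.
\end{equation}
We split $N$ into the set $N_1$ where $\tau_w(z)<\tau_\varepsilon(z)$ and the set
$N_2$ where $\tau_w(z)=\tau_\varepsilon(z)$.

For $z\in N_1$, the first and the last $w$-passages of $\gamma_z$ in
$(0,\tau_\varepsilon(z))$ are $\tau_w(z)$ and $\tau_\varepsilon(z)-\tau_w(z^*)$. Thus
$\tau_\varepsilon(z)\geq\tau_w(z)+\tau_w(z^*)$, and by convexity
\[
\tau_\varepsilon(z)^{-4}\leq\tfrac1{32}\big(\tau_w(z)^{-4}+\tau_w(z^*)^{-4}\big).
\]
The invariance of $dz$ and \eqref{eq:compare} yield
\begin{equation}\label{eq:indirect}
\int_{N_1}\tau_\varepsilon(z)^{-4}\,dz\leq\frac1{16}\int_N\tau_w(z)^{-4}\,dz
\leq\frac\varepsilon8F(128\varepsilon).
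\end{equation}

Now let $z=(\theta,s)\in N_2$, with $\ell=\tau_\varepsilon(z)<\infty$. Then
$\Phi_\theta$ is defined on $(0,\ell)\times[s-w,s+w]$, and it tends to a marked point
at some $(\ell,y)$ with $|y-s|\leq\varepsilon$. The segment from the origin to
$(\ell,y)$ is the development of a saddle connection $\sigma$. Since
$|y|\leq2\varepsilon$ and $\ell\geq\rho\geq12800\,\varepsilon$,
\begin{equation}\label{eq:near}
|\theta-\theta_\sigma|\leq2\varepsilon/\ell,\qquad \ell\geq0.999\,|\sigma|.
\end{equation}
We claim that $\sigma\in\Sigma_w$. By (a), an interior $\frac{2w}3$-passage of
$\sigma$ would be at least $\rho$ away from both ends. It would therefore occur
within distance $3\varepsilon$ of a point $\gamma_z(t)$ with
$\rho/2\leq t\leq\ell-\rho/2$. Since $\frac{2w}3+3\varepsilon\leq w$, fact (b) would
give a $w$-passage of $\gamma_z$ in $(0,\ell)$, which is excluded.

By \eqref{eq:near}, the points of $N_2$ which lead to a given $\sigma$ contribute at
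most
\[
2\varepsilon\cdot4\varepsilon\,(0.999\,|\sigma|)^{-5}\leq9\varepsilon^2|\sigma|^{-5}
\]
to the integral in \eqref{eq:lower}. Lemma \ref{lem:sum} gives
\begin{equation}\label{eq:direct}
\int_{N_2}\tau_\varepsilon(z)^{-4}\,dz\leq\frac{27\varepsilon^2}{2w}F(w)
\leq\frac\varepsilon8F(128\varepsilon).
\end{equation}
It remains to combine \eqref{eq:lower}, \eqref{eq:indirect} and \eqref{eq:direct}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:rays}]
Choose the integer $n\geq0$ with $256^{-n-1}<w/(c_0\rho)\leq256^{-n}$. By
monotonicity and $n$ applications of Lemma \ref{lem:step},
$F(w)\leq4^{-n}|\Theta|\rho^{-4}$. Since $4^{-n}\leq4(w/(c_0\rho))^{1/4}$, the lemma
follows.
\end{proof}

H\"older's inequality puts the result in the form in which it will be used.

\begin{Corollary}\label{cor:rays}
Suppose that $P\setminus V$ has at most one point, that $\rho$ is admissible and that
$0<w\leq c_0\rho$. Then, with $C$ depending only on $X$ and $V$,
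\[
\int_\Theta\frac{d\theta}{\tau_w(\theta)}\leq C\rho^{-17/16}w^{1/16}.
\]
\end{Corollary}

\section{Proof of the main result}\label{sec:proof}

Each eigenfunction is bounded, by \eqref{eq:expansion} and \eqref{eq:monotone}, so we
may assume that $\lambda$ is large. After subdividing the window, we may also assume
that $\eta=1/T$, where
\[
T=\lambda^{1/600}.\qquad\text{We also set}\qquad L=\lambda^{1/10000}.
\]
All constants below, and the meaning of ``large'', depend only on $X$, $V$, $E$ and
on the order of the estimate. In particular, they do not depend on the points and
parameters that we are about to choose. We call \emph{negligible} a quantity which is
$O(\lambda^{-n})$ for every $n$, and we write it $O(\lambda^{-\infty})$.

There is $c_1>0$ such that $B(y,c_1d(y,V))$ is an embedded flat disc for all
$y\notin V$. Interior elliptic estimates on discs of radius $1/\lambda$ then show
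that a normalized eigenfunction $u$ of frequency $\mu\in[\lambda,\lambda+1]$
satisfies
\begin{equation}\label{eq:apriori}
|u(y)|\leq C\lambda,\qquad|\nabla u(y)|\leq C\lambda^2
\qquad\text{if }d(y,V)\geq\lambda^{-1/2}.
\end{equation}

Let $P\supset V$ be finite, let $\rho$ be admissible, and let $p\in P$. Given $w$
with $\lambda^{-0.49}\leq w\leq c_0\rho$, put
\[
b=w/L^2,\qquad R=Lb,\qquad M=\lambda b,\qquad
\tau(\theta)=\min\{\tau_w(\theta),T\}\geq\rho.
\]
For large $\lambda$ we have
\begin{equation}\label{eq:scales}
TL^2\leq\lambda b^2,\qquad b\geq4\lambda^{-1/2}.
\end{equation}
We claim that, for $x\notin V$ with $d(x,p)\leq b/8$,
\begin{equation}\label{eq:claim}
\sum_{\lambda\leq\lambda_j\leq\lambda+1/T}|\phi_j(x)|^2
\leq C\lambda\int_{\Theta_p}\frac{d\theta}{\tau(\theta)}.
\end{equation}

Let us first deduce Theorem \ref{thm:main}. By Corollary \ref{cor:rays}, if
$P\setminus V$ has at most one point, the right-hand side of \eqref{eq:claim} is at
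most
\[
C\lambda\big(T^{-1}+(\rho^{-17}w)^{1/16}\big).
\]
It is therefore enough to arrange that $\rho^{-17}w\leq CT^{-16}$. Note that
$16/600<0.0267$, and put $d_0=\lambda^{-0.027}$.
\begin{itemize}
\item If $d(x,V)\leq d_0$, we take $P=V$, a fixed admissible $\rho$, the point
$p\in V$ nearest to $x$, and $w=8L^2d_0$. Then $d(x,p)\leq d_0=b/8$ and
$\rho^{-17}w\leq C\lambda^{-0.0268}$.
\item If $d(x,V)>d_0$, we take $P=V\cup\{x\}$, $p=x$, $w=\lambda^{-0.49}$ and
$\rho=cd_0$, which is admissible for a small constant $c$. Then
$\rho^{-17}w\leq C\lambda^{-0.031}$.
\end{itemize}
In both cases $\lambda^{-0.49}\leq w\leq c_0\rho$ for large $\lambda$, and
\eqref{eq:main} follows. The rest of the section is devoted to \eqref{eq:claim}. We
write $\alpha=\alpha_p$ and identify $\Theta_p$ with $[0,\alpha)$.

\subsection{Wave packets along the rays}

Fix an even function $\zeta\in C_c^\infty(-1,1)$ equal to $1$ on
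$[-\frac12,\frac12]$. Fix also a Schwartz function $h_0$ with $\widehat h_0=1$ on
$[-1,1]$, where $\widehat f(\nu)=\int f(\varphi)e^{i\nu\varphi}d\varphi$. The function
\[
h(\varphi)=Mh_0(M\varphi)\,\zeta(M\varphi/L)
\]
is supported in $|\varphi|\leq L/M$, and
\begin{equation}\label{eq:hhat}
\widehat h(\nu)=1+O(\lambda^{-\infty})\qquad\text{for }|\nu|\leq M.
\end{equation}
For $\mu\in[\lambda,\lambda+1]$ we define a solution of $(\Delta+\mu^2)B=0$ on $\R^2$
by
\[
B(y)=\int h(\varphi)e^{-i\mu(y_1\cos\varphi+y_2\sin\varphi)}\,d\varphi
=:e^{-i\mu y_1}A(y).
\]
For $|y|\leq2T$, every multi-index $k$ and every $n$,
\begin{equation}\label{eq:symbol}
|\partial_y^kA|+|\partial_y^k\partial_\mu A|
\leq C_{k,n}\,b^{-|k|}(1+|y_2|/b)^{-n}.
\end{equation}
To see this, substitute $\xi=M\varphi$, so that
\[
A(y)=\int h_0(\xi)\zeta(\xi/L)\,e^{-i\mu q}\,e^{-i\mu y_2\xi/M}\,d\xi,
\qquad q=y_1(\cos\varphi-1)+y_2(\sin\varphi-\varphi).
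\]
On the support of the integrand, $\mu q$ and its $\xi$-derivatives are
$O(\lambda TL^2/M^2)$, hence bounded by \eqref{eq:scales}. So $A(y)$ is the Fourier
transform, evaluated at $-\mu y_2/M$, of a function which stays in a bounded subset
of the Schwartz space. The same is true after applying $b\partial_{y_1}$,
$b\partial_{y_2}$ or $\partial_\mu$, since these produce factors whose
$\xi$-derivatives of all orders are $O(1+|\xi|)$. As $\mu/M\sim1/b$, this proves
\eqref{eq:symbol}.

Let $S$ be a smooth function equal to $0$ on $(-\infty,-1]$ and to $1$ on
$[1,\infty)$. For $0<t\leq T$ put
\[
S_t(y)=S\Big(\frac{y_1-t}b\Big),\qquad\chi(y)=\zeta\Big(\frac{y_2}{2R}\Big),\qquad
g_t=\chi\,\big(2\,\partial_1S_t\,\partial_1B+B\,\partial_1^2S_t\big).
\]
The function $g_t$ is supported in $Q_t=[t-b,t+b]\times[-2R,2R]$. By
\eqref{eq:symbol}, both $g_t$ and $T^{-1}\partial_\mu g_t$ have the form
\begin{equation}\label{eq:packet}
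e^{-i\mu y_1}a(y),\qquad\operatorname{supp}a\subset Q_t,\qquad
\|\partial^ka\|_{L^2}\leq C_k\lambda b^{-|k|}.
\end{equation}

We now transplant these functions to $X$. By (c), $\Phi_\theta$ is a local isometry
from the strip $(0,\tau(\theta))\times[-w,w]$ into $X\setminus P$. We continue along
the strip the parallel frame used in \eqref{eq:expansion}, so that
$u_\theta=u\circ\Phi_\theta$ is a scalar function. Let
\[
I_\theta=\big[\tfrac12\rho,\tfrac34\tau(\theta)\big],\qquad\text{so that}\qquad
|I_\theta|\geq\tfrac14\tau(\theta).
\]
By (b), $d(\gamma_\theta(t),P)>w$ for $\rho/5\leq t\leq\frac45\tau(\theta)$. Since
$R=w/L$, the ball $B(\gamma_\theta(t),10R)$ is then an embedded flat disc on which
\eqref{eq:apriori} holds. In particular, $\Phi_\theta$ is injective on $Q_t$ for
$t\in I_\theta$. Let $\psi^\mu_{\theta,t}$ be the section of $E$ given by
$\overline{g_t}$ on $\Phi_\theta(Q_t)$ and by zero elsewhere. Thus
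\[
\langle u,\psi^\mu_{\theta,t}\rangle=\int_{\R^2}u_\theta\,g_t\,dy .
\]

\subsection{A representation formula}

\begin{Lemma}\label{lem:repr}
Let $u$ be a normalized eigenfunction of frequency $\mu\in[\lambda,\lambda+1]$. For
$r\leq b/8$ and all $\theta_0$,
\[
u(r,\theta_0)=\frac i{2\alpha}\int_0^\alpha\!\!\int_{I_\theta}
K(\mu r,\theta_0-\theta)\,\langle u,\psi^\mu_{\theta,t}\rangle\,
\frac{dt\,d\theta}{|I_\theta|}+O(\lambda^{-\infty}).
\]
\end{Lemma}

\begin{proof}
We first show that $\langle u,\psi^\mu_{\theta,t}\rangle$ is essentially independent
of $t$. Let $r_1=\rho/4$ and $\Psi=(1-S_t)\chi B$. By \eqref{eq:symbol}, $B$ and its
derivatives are negligible for $|y_2|\geq R$, $|y|\leq2T$. Therefore
$(\Delta+\mu^2)\Psi=-g_t+O(\lambda^{-\infty})$ in the region
$\{|y|>r_1,\ y_1>0\}$. The part of $\operatorname{supp}\Psi$ in this region lies in
the strip, where $(\Delta+\mu^2)u_\theta=0$. Moreover $S_t=0$ near $|y|=r_1$. Green's
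formula and \eqref{eq:apriori} give, in polar coordinates $(r,\vartheta)$,
\begin{equation}\label{eq:green}
\langle u,\psi^\mu_{\theta,t}\rangle
=r_1\int_{-\pi/2}^{\pi/2}\big(u_\theta\,\partial_r(\chi B)
-\chi B\,\partial_ru_\theta\big)\Big|_{r=r_1}d\vartheta+O(\lambda^{-\infty}).
\end{equation}
Consider the function
\[
\widetilde B(r,\vartheta)=\int h(\varphi)\,\zeta(\vartheta-\varphi)\,
e^{-i\mu r\cos(\vartheta-\varphi)}\,d\varphi,\qquad\vartheta\in\R,
\]
which is supported in $|\vartheta|<\pi/2$. Near $r=r_1$, it coincides with $B$ where
$|y_2|\leq2R$. Where $|y_2|\geq R$, it is negligible together with
$\partial_r\widetilde B$, because the extra factor $\zeta(\vartheta-\varphi)$ does not
affect the proof of \eqref{eq:symbol}. Hence we may replace $\chi B$ by
$\widetilde B$ in \eqref{eq:green}, and obtain
\begin{equation}\label{eq:transport}
\langle u,\psi^\mu_{\theta,t}\rangle=W(\theta)+O(\lambda^{-\infty}),
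\end{equation}
where
\[
W(\theta)=r_1\int_\R\big(u(r_1,\theta+\vartheta)\,\partial_r\widetilde B(r_1,\vartheta)
-\partial_ru(r_1,\theta+\vartheta)\,\widetilde B(r_1,\vartheta)\big)\,d\vartheta .
\]
By \eqref{eq:apriori}, $|W|\leq C\lambda^2$.

We next compute the coefficients in
$W(\theta)=\sum_{\nu\in\Lambda}W_\nu e^{i\nu\theta}$. Since $\widetilde B$ is a
convolution in $\vartheta$,
\[
\int_\R\widetilde B(r,\vartheta)e^{i\nu\vartheta}\,d\vartheta
=\widehat h(\nu)\,Z_{|\nu|}(\mu r),\qquad
Z_\nu(z):=\int_\R\zeta(\vartheta)e^{-iz\cos\vartheta+i\nu\vartheta}\,d\vartheta .
\]
Inserting \eqref{eq:expansion} and writing $z_1=\mu r_1$, we find
\[
W_\nu=c_\nu\,\widehat h(\nu)\,z_1
\big(J_{|\nu|}Z_{|\nu|}'-J_{|\nu|}'Z_{|\nu|}\big)(z_1).
\]
We have $\lambda^{1/2}\leq M\leq z_1/4$. By \eqref{eq:hhat} and
\eqref{eq:wronskian}, it follows that
\[
c_\nu=\tfrac i2\,e^{i\pi|\nu|/2}\,W_\nu+O(\lambda^{-\infty})
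\qquad\text{for }|\nu|\leq M.
\]
For $|\nu|>M$ and $r\leq b/8$, we have $2\mu r\leq\mu b/4\leq|\nu|/2$. So
\eqref{eq:monotone}, together with \eqref{eq:apriori} on the circle of radius $b/4$,
gives
\[
|J_{|\nu|}(\mu r)|\leq2^{-|\nu|/2},\qquad
|c_\nu J_{|\nu|}(\mu r)|\leq2^{-|\nu|/2}|c_\nu J_{|\nu|}(\mu b/4)|
\leq C\lambda\,2^{-|\nu|/2}.
\]
These modes are therefore negligible both in \eqref{eq:expansion} and in the series
below. Using $|J_{|\nu|}|\leq1$ for the $O(M)$ remaining modes, we get
\begin{align*}
u(r,\theta_0)&=\frac i2\sum_{\nu\in\Lambda}e^{i\pi|\nu|/2}J_{|\nu|}(\mu r)\,
W_\nu\,e^{i\nu\theta_0}+O(\lambda^{-\infty})\\
&=\frac i{2\alpha}\int_0^\alpha K(\mu r,\theta_0-\theta)\,W(\theta)\,d\theta
+O(\lambda^{-\infty}).
\end{align*}
To conclude, average \eqref{eq:transport} over $t\in I_\theta$ and use
\eqref{eq:bounded}.
\end{proof}

\subsection{Almost orthogonality}

The strips may cross each other, and themselves, many times. The next lemma shows
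that these crossings do not matter. Let
$\mathcal D=\{(\theta,t):0\leq\theta<\alpha,\ t\in I_\theta\}$.

\begin{Lemma}\label{lem:orth}
For $f\in L^2(\mathcal D)$ and $\mu\in[\lambda,\lambda+1]$,
\[
\Big\|\iint_{\mathcal D}f(\theta,t)\,\psi^\mu_{\theta,t}\,dt\,d\theta
\Big\|_{L^2(X)}^2\leq C\lambda\,\|f\|_{L^2(\mathcal D)}^2 .
\]
The same holds with $T^{-1}\partial_\mu\psi^\mu_{\theta,t}$ in place of
$\psi^\mu_{\theta,t}$.
\end{Lemma}

\begin{proof}
We only use \eqref{eq:packet}, so the two statements have the same proof. Suppose
that $\Phi_\theta(Q_t)$ and $\Phi_{\theta'}(Q_{t'})$ intersect. Then both lie in the
flat disc $B(\gamma_\theta(t),10R)$, and
$d(\gamma_\theta(t),\gamma_{\theta'}(t'))\leq6R$. Let $\omega\in[0,\pi]$ be the angle
between $\dot\gamma_\theta(t)$ and $\dot\gamma_{\theta'}(t')$ in this disc. The two
packets have linear phases whose gradients differ by $2\mu\sin(\omega/2)$.
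Integration by parts and \eqref{eq:packet} give, for every $n$,
\begin{equation}\label{eq:angle}
|\langle\psi^\mu_{\theta,t},\psi^\mu_{\theta',t'}\rangle|
\leq C_n\lambda^2(1+M\omega)^{-n}.
\end{equation}
This is negligible if $\omega\geq L/M$.

Assume that $\omega<L/M$. In the chart $\Phi_\theta$, the geodesic $\gamma_{\theta'}$
near the time $t'$ is a line which passes within $6R$ of $(t,0)$ and makes the angle
$\omega$ with the axis. Follow this line backwards for a time at most $T$. By
\eqref{eq:scales}, it stays within
\[
6R+TL/M\leq7R<w
\]
of the axis, so it represents $\gamma_{\theta'}$ as long as $y_1>0$. The image of the
strip contains no marked point, while $\gamma_{\theta'}(0)=p$. Hence
$t'\geq t-6R$, and by symmetry $|t-t'|\leq6R$.

It follows that $\gamma_{\theta'}(\rho/2)$ is represented by a point of the line with
$y_1=\rho/2+O(R)$. There $\Phi_\theta$ is the polar chart around $p$, and
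$\gamma_{\theta'}$ is radial. So the line passes through the origin. Consequently
$\theta'=\theta\pm\omega$ modulo $\alpha$, and on the disc under consideration the
two charts differ by the rotation of angle $\pm\omega$ about the origin. On $Q_t$,
this rotation changes $y_1$ by at most $T\omega^2+2R\omega\leq b$. Therefore
$|t-t'|\leq3b$.

Together with \eqref{eq:angle}, this proves that on all of
$\mathcal D\times\mathcal D$
\[
|\langle\psi^\mu_{\theta,t},\psi^\mu_{\theta',t'}\rangle|
\leq\frac{C\lambda^2\,\mathbf 1_{|t-t'|\leq3b}}
{\big(1+M\operatorname{dist}(\theta-\theta',\alpha\Z)\big)^2}+O(\lambda^{-\infty}).
\]
The integral of the right-hand side in $(\theta',t')\in\mathcal D$ is at most
$C\lambda^2b/M=C\lambda$. Schur's test completes the proof.
\end{proof}

\subsection{Proof of \eqref{eq:claim}}

Let $x=(r,\theta_0)$ with $r\leq b/8$, and let
$\mathcal I=\int_0^\alpha\tau(\theta)^{-1}d\theta$. Define
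\[
G^\mu=-\frac i{2\alpha}\iint_{\mathcal D}\overline{K(\mu r,\theta_0-\theta)}\;
\psi^\mu_{\theta,t}\,\frac{dt\,d\theta}{|I_\theta|}.
\]
By Lemma \ref{lem:repr},
\begin{equation}\label{eq:reproduce}
\phi_j(x)=\langle\phi_j,G^{\lambda_j}\rangle+O(\lambda^{-\infty})
\qquad\text{if }\lambda\leq\lambda_j\leq\lambda+1/T.
\end{equation}
By Lemma \ref{lem:kernel}, both $K(\mu r,\cdot)$ and its derivative in $\mu$ are
uniformly bounded. Since
$\iint_{\mathcal D}|I_\theta|^{-2}\,dt\,d\theta\leq4\mathcal I$, Lemma
\ref{lem:orth} gives
\begin{equation}\label{eq:G}
\|G^\mu\|_{L^2}^2+T^{-2}\|\partial_\mu G^\mu\|_{L^2}^2\leq C\lambda\,\mathcal I .
\end{equation}
We remove the dependence of $G^{\lambda_j}$ on $j$ as in Gallagher's proof of the
large sieve inequality. For $\lambda_j$ in the window,
\[
|\langle\phi_j,G^{\lambda_j}\rangle|^2\leq2|\langle\phi_j,G^\lambda\rangle|^2
+\frac2T\int_\lambda^{\lambda+1/T}|\langle\phi_j,\partial_\mu G^\mu\rangle|^2\,d\mu .
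\]
By Bessel's inequality and \eqref{eq:G}, the sum of the right-hand side over $j$ is
at most $C\lambda\mathcal I$. By \eqref{eq:count}, the errors in
\eqref{eq:reproduce} have a negligible sum of squares, and this is absorbed because
$\mathcal I\geq\alpha/T$. This proves \eqref{eq:claim}, and with it Theorem
\ref{thm:main}. \qed

\appendix

\section{Boundedness of the kernel}

We include a proof of \eqref{eq:bounded}, along the lines of \cite{FFFP1,FFFP2,F},
because we need it for all $(\alpha,\beta)$ and together with a bound on the
derivative.

\begin{Lemma}\label{lem:kernel}
There is $C=C(\alpha,\beta)$ such that, for all $z>0$ and $\theta\in\R$,
\[
|K(z,\theta)|\leq C,\qquad|z\,\partial_zK(z,\theta)|\leq C(1+z).
\]
\end{Lemma}

\begin{proof}
Schl\"afli's formula \cite[10.32.4]{DLMF}, extended by continuity to the imaginary
axis, reads
\[
e^{i\pi|\nu|/2}J_{|\nu|}(z)=\frac1{2\pi}\int_{-\pi}^\pi e^{iz\cos s-i\nu s}\,ds
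-\frac{\sin\pi|\nu|}\pi\int_0^\infty e^{-iz\cosh s-|\nu|s}\,ds,
\]
the last term being absent for $\nu=0$. For $0<\varepsilon\leq1$, let $K_\varepsilon$
be the series \eqref{eq:kernel} with the extra factor $e^{-\varepsilon|\nu|}$. Put
\[
\Gamma_+(s,\theta)=\sum_{\nu\in\Lambda,\ \nu\geq0}e^{-s|\nu|+i\nu\theta},\qquad
\Gamma_-(s,\theta)=\sum_{\nu\in\Lambda,\ \nu<0}e^{-s|\nu|+i\nu\theta},
\]
and set $\Gamma=\Gamma_++\Gamma_-$, $\widetilde\Gamma=\Gamma_+-\Gamma_-$. Then
\begin{equation}\label{eq:Keps}
K_\varepsilon(z,\theta)=\frac1{2\pi}\int_{-\pi}^\pi e^{iz\cos s}\,
\Gamma(\varepsilon,\theta-s)\,ds
-\frac1\pi\int_0^\infty e^{-iz\cosh s}D(s+\varepsilon,\theta)\,ds,
\end{equation}
where
\[
D(s,\theta)=\sum_{\nu\in\Lambda}\sin(\pi|\nu|)\,e^{-s|\nu|+i\nu\theta}
=\frac{\widetilde\Gamma(s,\theta+\pi)-\widetilde\Gamma(s,\theta-\pi)}{2i}.
\]
The series $\Gamma_\pm$ are geometric. For $0<s\leq2$ and $|\theta|\leq\alpha/2$,
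summing them gives $\Gamma_\pm=\frac\alpha{2\pi}(s\mp i\theta)^{-1}+O(1)$, so that
\[
|\Gamma(s,\theta)|\leq C+\frac{Cs}{s^2+\theta^2},\qquad
|\widetilde\Gamma(s,\theta)|\leq C+\frac{C|\theta|}{s^2+\theta^2}.
\]
Both moduli are $\alpha$-periodic in $\theta$. Hence, uniformly in $\varepsilon$ and
$\theta$,
\[
\int_{-\pi}^\pi|\Gamma(\varepsilon,\theta-s)|\,ds
+\int_0^1|D(s+\varepsilon,\theta)|\,ds\leq C.
\]
Moreover $|D|+|\partial_sD|\leq Ce^{-cs}$ for $s\geq1$, since $\nu=0$ does not
contribute to $D$. By \eqref{eq:Keps}, $|K_\varepsilon|\leq C$.

Now apply $z\partial_z$ to \eqref{eq:Keps}. The first integral, and the part
$s\leq1$ of the second, give $O(z)$. In the part $s\geq1$ we first substitute
$v=z\cosh s$, which turns it into
\[
\int_{z\cosh1}^\infty e^{-iv}\,\frac{D(s+\varepsilon,\theta)}{z\sinh s}\,dv .
\]
At fixed $v$ we have $z\partial_zs=-\coth s$. So $z\partial_z$ of this integral is
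bounded by
\[
C|D(1+\varepsilon,\theta)|+C\int_1^\infty(|D|+|\partial_sD|)(s+\varepsilon,\theta)\,ds
\leq C.
\]
Finally, $J_\nu$ and $J_\nu'$ decay superexponentially as $\nu\to\infty$, locally
uniformly in $z>0$, so we may let $\varepsilon\to0$.
\end{proof}

\section{Two estimates for Bessel functions}

\begin{Lemma}
For $\nu>0$ and $0\leq2z\leq z'\leq\nu/2$,
\begin{equation}\label{eq:monotone}
0\leq J_\nu(z)\leq2^{-\nu/2}J_\nu(z').
\end{equation}
\end{Lemma}

\begin{proof}
The function $J_\nu$ is positive on $(0,\nu]$. By Bessel's equation,
$f=zJ_\nu'/J_\nu$ satisfies $zf'=\nu^2-z^2-f^2$ and $f(0^+)=\nu$. On $(0,\nu/2]$ we
have $f'>0$ wherever $f=\nu/2$. Hence $f\geq\nu/2$ on this interval, and
\eqref{eq:monotone} follows by integration.
\end{proof}

\begin{Lemma}
Let $Z_\nu$ be as in the proof of Lemma \ref{lem:repr}. For every $n$, uniformly for
$z\geq1$ and $0\leq\nu\leq z/4$,
\begin{equation}\label{eq:wronskian}
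z\,(J_\nu Z_\nu'-J_\nu'Z_\nu)(z)=-2i\,e^{-i\pi\nu/2}+O(z^{-n}).
\end{equation}
\end{Lemma}

\begin{proof}
Let $\mathcal C$ be the contour made of three straight pieces, joining in this order
$-\frac\pi2-i\infty$, $-\frac\pi2$, $\frac\pi2$ and $\frac\pi2+i\infty$. The
Schl\"afli--Sommerfeld integral for the Hankel function \cite[10.9.18]{DLMF} can be
written as
\[
\pi e^{-i\pi\nu/2}H^{(2)}_\nu(z)
=\int_{\mathcal C}e^{-iz\cos\vartheta+i\nu\vartheta}\,d\vartheta .
\]
Extend $\zeta$ by zero to the vertical half-lines. The difference between this
integral and $Z_\nu(z)$ is the same integral with the factor $1-\zeta$. On the
support of this factor, the derivative of the phase satisfies
\[
|z\sin\vartheta+\nu|\geq\tfrac13z|\sin\vartheta|\geq cz.
\]
The exponential has modulus $1$ on the horizontal piece, and at most
$e^{-\frac z2\sinh|\operatorname{Im}\vartheta|}$ on the vertical ones. We integrate by
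parts repeatedly along $\mathcal C$. No boundary terms arise at the corners, because
the integrand is holomorphic near them. Thus the difference and its $z$-derivative
are $O(z^{-n})$ for every $n$.

It remains to use the Wronskian identity
$J_\nu(H^{(2)}_\nu)'-J_\nu'H^{(2)}_\nu=-2i/(\pi z)$, see \cite[10.5.4]{DLMF}, and the
bounds $|J_\nu|\leq1$ and $|J_\nu'|=|\frac\nu zJ_\nu-J_{\nu+1}|\leq2$.
\end{proof}

\end{document}
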